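# Metric entropy of algebraic sets in arbitrary norms, and optimal polynomial meshes on every compact set

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unit ball of an $n$-dimensional subspace of any normed space is covered by $(3/\varepsilon)^n$ balls of radius $\varepsilon$. We prove a nonlinear version. If $p$ is a polynomial map of degree $d$ from $\mathbb R^n$ into any normed space, the part of its image in the unit ball is covered by $(500d/\varepsilon)^n$ such balls. This bound and its extension to semialgebraic sets are sharp up to the absolute constant. As a consequence, every compact subset of $\mathbb R^n$ or $\mathbb C^n$ has an optimal polynomial mesh. We also prove the sharp Euclidean bound $K(C/\varepsilon)^n$ for the $(K,n)$-regular sets of Zhang and Kileel, which disproves their conjecture that the ambient dimension must appear.

## 1. Introduction

For a subset $S$ of a normed space $X$, let $\mathcal N(S,\varepsilon)$ be the least size of an $\varepsilon$-net in $S$. Let $\mathcal P(S,\varepsilon)$ be the largest size of a subset whose pairwise distances exceed $\varepsilon$. A maximal such subset is a net, so $\mathcal N\le \mathcal P$.

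We write $B_X$ for the closed unit ball and $\|q\|_E=\sup_E|q|$. Throughout, $n,d\ge1$ are integers, $0<\varepsilon\le1$, and $C$ denotes an absolute constant that may change from line to line.

### 1.1 Previous results

**Covering numbers.** The Vitushkin–Ivanov theory [YC] bounds the covering numbers of semialgebraic subsets of $\mathbb R^N$, with constants that grow rapidly in $N$. For varieties, better constants follow from the tube estimates of Lotz [Lo] and Basu–Lerario [BL].

The best general bound we know is due to Zhang and Kileel [ZK1]. They call $V\subset\mathbb R^N$ *$(K,n)$-regular* if:

- for $0\le j\le n$, almost every affine plane of codimension $j$ meets $V$ in at most $K$ path components;
- for $j>n$, almost every affine plane of codimension $j$ misses $V$.

For such $V\subset[-1,1]^N$ they prove, in the Euclidean norm,
$$\mathcal N(V,\varepsilon)\le 2K\,(2nN^{3/2}/\varepsilon)^n .$$
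For the image of a degree $d$ map $\mathbb R^n\to\mathbb R^N$, intersected with the unit ball, this gives
$$\log\mathcal N\le n\log(1/\varepsilon)+O(n\log d+n\log N).$$
The image can span a space of dimension $N=\binom{n+d}{n}$, so the last term can have order $n^2$ or more. Zhang and Kileel conjectured that a factor $N^n$ is necessary for regular subsets of the Euclidean unit ball. They also asked whether the dependence on $N$ can be improved for varieties and semialgebraic sets [ZK1, §2.1]. Transferring their bound to other norms by John's theorem costs a further power of $N$.

**Polynomial meshes.** A *polynomial mesh* on a compact set $E$ in $\mathbb R^n$ or $\mathbb C^n$ is a sequence of finite sets $A_d\subset E$ such that $\|q\|_E\le c\|q\|_{A_d}$ whenever $\deg q\le d$, with $c$ independent of $d$ [CL]. It is *optimal* if $|A_d|=O(d^n)$.

For general compact sets the best known size is $O((d\log d)^n)$, due to Bloom, Bos, Calvi and Levenberg [BBCL]. Kroó [Kr] conjectured that convex bodies have optimal meshes, and Dai and Prymak [DP] proved this. Recent work treats uniformly perfect subsets of $\mathbb R$ [PV] and quasicircles in $\mathbb C$ [PPV]. The general case remained open even for $n=1$.

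### 1.2 New results

A semialgebraic set has *complexity at most $\Delta$*, where $\Delta\ge1$ is an integer, if it is a Boolean combination of sign conditions on polynomials whose degrees sum to at most $\Delta$. By summing squares, the common zero set of any number of polynomials of degree at most $\delta$ has complexity at most $2\delta$.

**Theorem 1.** *Let $X$ be any normed space, and let $p$ be an $X$-valued polynomial map of degree at most $d$.*

*(a) If $X$ is real and $p:\mathbb R^n\to X$, then*
$$\mathcal P\big(p(\mathbb R^n)\cap B_X,\varepsilon\big)\le(500\,d/\varepsilon)^n .$$

*(b) If $X$ is complex and $p:\mathbb C^n\to X$, then $\mathcal P\big(p(\mathbb C^n)\cap B_X,\varepsilon\big)\le(500\,d/\varepsilon^2)^n$.*

*(c) If $X$ is real, $p:\mathbb R^k\to X$, and $Z\subset\mathbb R^k$ is semialgebraic of dimension at most $n\le k$ and complexity at most $\Delta$, then*
$$\mathcal P\big(p(Z)\cap B_X,\varepsilon\big)\le C^k\Delta^{k-n}(d/\varepsilon)^n .$$

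Nothing is assumed about the norm, the dimension of $X$, the coefficients of $p$, or the size of the parameters. By translating and scaling, the bounds hold in every ball. In particular, $p(\mathbb R^n)$ has doubling dimension $O(n\log 2d)$ in every norm. Section 3.3 shows that (a) and (c) are sharp.

**Theorem 2.** *Every compact set has an optimal polynomial mesh. More precisely, let $m\ge1$ be an integer.*

*(a) Every compact $E\subset\mathbb R^n$ has a subset $A$ with $|A|\le(500md)^n$ such that*
$$\|q\|_E\le\sec\Big(\frac{\pi}{2m}\Big)\|q\|_A\quad\text{for all real polynomials } q \text{ of degree at most } d.$$

*(b) Every compact $E\subset\mathbb C^n$ has a subset $A$ with $|A|\le(2000md)^n$ such that $\|q\|_E\le2^{1/m}\|q\|_A$ for all complex polynomials $q$ of degree at most $d$.*

*(c) If $E\subset\mathbb C^k$ is compact and its Zariski closure has dimension $n$, then $E$ has a mesh with constant $2$ and $O_E(d^n)$ points.*

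The constant in (a) is the one in the Ehlich–Zeller inequality for an interval [EZ].

The next theorem uses only the dimension and degree of a variety.

**Theorem 3.** *Let $V\subset\mathbb C^k$ be an algebraic set of pure dimension $n$ and degree $D$. Let $p:\mathbb R^k\to X$ be a polynomial map of degree at most $d$ into any real normed space. Then*
$$\mathcal P\big(p(V\cap\mathbb R^k)\cap B_X,\varepsilon\big)\le D\,(C\Lambda d/\varepsilon)^n,\qquad \Lambda=\min\Big\{1+\frac{\varepsilon D}{nd},\ n\log^2(2D)\Big\}.$$

We do not know whether $\Lambda$ can be removed. For complex points some loss is unavoidable (Remark 9).

In the Euclidean norm no algebraic structure is needed.

**Theorem 4.** *If $V\subset\mathbb R^N$ is $(K,n)$-regular and $B$ is the Euclidean unit ball, then*
$$\mathcal P(V\cap B,\varepsilon)\le 2K(69/\varepsilon)^n .$$

Thus the conjecture of [ZK1] is false. A union of $K$ mutually orthogonal $n$-dimensional subspaces shows that Theorem 4 is sharp up to the constants.

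### 1.3 Method

The volume proof of the linear bound needs a translation-invariant measure. We use instead the Bergman density of a finite-dimensional space of holomorphic forms. Its total mass is the dimension of that space, and Hörmander's $L^2$ estimate bounds from below the mass of each small ball. This works for every norm because the logarithm of a complex norm is plurisubharmonic.

Nazarov [Na] used Hörmander's estimate for arbitrary convex bodies in his proof of the Bourgain–Milman inequality. Localizing Bergman kernels with singular weights is a standard technique; see Herbort [He] and Błocki [Bł]. Theorem 4 has an independent proof by random sampling, in the spirit of Clarkson–Shor [CS] and Haussler's packing lemma [Ha].

## 2. Packing on a complex variety

Let $V\subset\mathbb C^k$ be algebraic of pure dimension $n$ and degree $D$. We use the standard description of $V$ as a branched cover [Chi]. For a generic linear map $L:\mathbb C^k\to\mathbb C^n$:

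- $|z|=O(1+|Lz|)$ on $V$;
- there is a set $\Sigma\subset\mathbb C^n$, the zero set of a nonzero polynomial, such that $Y=V\setminus L^{-1}(\Sigma)$ is smooth and dense in $V$, and $L:Y\to\mathbb C^n\setminus\Sigma$ is an unramified holomorphic covering with $D$ sheets.

The manifold $Y$ is a smooth affine variety, so it is Stein. By enlarging $\Sigma$, we can make $Y$ avoid any given algebraic subset of $V$ of smaller dimension.

Call an integer $\kappa\ge0$ an *interpolation degree* of $V$ if, for some such $L,\Sigma$ and some $\xi_0\notin\Sigma$, every function on the fibre $V\cap L^{-1}(\xi_0)$ is the restriction of a polynomial of degree at most $\kappa$. One can always take $\kappa=D-1$. In particular, $\kappa=0$ works for $V=\mathbb C^n$.

**Proposition 5.** *Let $V$ have interpolation degree $\kappa$. Let $F:\mathbb C^k\to\mathbb C^N$ be a polynomial map of degree at most $d$, and let $0<r\le1$. Suppose that $y_1,\dots,y_M\in V$ satisfy*
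$$\|F(y_i)\|_\infty\le1,\qquad \|F(y_i)-F(y_j)\|_\infty\ge2r\quad(i\ne j).$$
*Then*
$$M\le 8\,(20/r^2)^{n+1}\,D\,e^n\,(d+\kappa/n)^n .$$

For an $(n,0)$-form $f$, write $|f|^2$ for the measure $i^{n^2}f\wedge\bar f$. We use two standard facts. The first is that a locally square-integrable holomorphic function on the complement of a hypersurface extends holomorphically across it. The second is the following case of Hörmander's theorem [Hö], in Demailly's form [De, Théorème 4.1].

**The $L^2$ estimate.** *Let $Y'$ be a Stein manifold of dimension $n$, and let $\Phi$ be smooth and plurisubharmonic on $Y'$. Let $\chi$ be a smooth real function, and let $f$ be a holomorphic $n$-form on a neighbourhood of its support. Suppose that $H\ge0$ is continuous, vanishes off that support, and satisfies*
$$i\partial\chi\wedge\bar\partial\chi\le H\, i\partial\bar\partial\Phi .$$
*Then there is an $(n,0)$-form $u$ with*
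$$\bar\partial u=\bar\partial\chi\wedge f,\qquad \int_{Y'}|u|^2e^{-\Phi}\le\int_{Y'}H|f|^2e^{-\Phi},$$
*provided the right side is finite.*

**Proof of Proposition 5.**

*Step 0: reductions.* The bound is continuous in $r$. We may therefore decrease $r$ slightly and assume that the separation inequalities are strict. After multiplying $F$ by a constant slightly below $1$, all the inequalities are strict. They then survive the following changes:

1. append the coordinates $\eta z_1,\dots,\eta z_k$ to $F$, with $\eta>0$ small;
2. move the $y_i$ slightly, so that they lie in $Y$;
3. replace $\|\cdot\|_\infty$ by the $\ell_{2q}$ norm $\|\cdot\|$, with $q$ a large integer.

Now $F$ is injective, and the open sets
$$\Omega_i=\{z\in Y:\|F(z)-F(y_i)\|<r\}$$
are bounded and pairwise disjoint. Put
$$R=\max(1,\|F\|/2),\qquad w=R^{-2(n+1)} .$$
Then $w=1$ on each $\Omega_i$. Let $\mathcal A$ be the space of holomorphic $n$-forms $g$ on $Y$ with
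$$\|g\|_{\mathcal A}^2=\int_Y|g|^2w<\infty .$$
The form $\omega=L^*(d\xi_1\wedge\dots\wedge d\xi_n)$ vanishes nowhere on $Y$.

*Step 1: the dimension of $\mathcal A$.* We show that
$$\dim\mathcal A\le D\,e^n(d+\kappa/n)^n. \tag{1}$$

Choose polynomials $b_1,\dots,b_D$ of degree at most $\kappa$ whose restrictions form a basis of the functions on the fibre over $\xi_0$. For $g=\gamma\omega\in\mathcal A$ and $\xi\notin\Sigma$, set
$$T_jg(\xi)=\sum_{z\in Y,\ Lz=\xi}b_j(z)\gamma(z).$$
Let $a=(n+1)d+\kappa$. On $Y$ we have $|b_j|^2/w=O((1+|Lz|)^{2a})$. By Cauchy–Schwarz,
$$\int_{\mathbb C^n\setminus\Sigma}|T_jg(\xi)|^2(1+|\xi|)^{-2a}\,d\mathrm{vol}(\xi)<\infty .$$
Hence $T_jg$ extends to an entire function. Monomials are orthogonal for radial weights, and a monomial of degree $l$ is square integrable for this weight only if $l<a-n$. So $T_jg$ is a polynomial of degree at most $a-n-1$.

The $b_j$ also give a basis on every fibre near $\xi_0$. If all $T_jg$ vanish, then $g$ vanishes above a neighbourhood of $\xi_0$. Every component of $Y$ meets the fibre over $\xi_0$, since $\mathbb C^n\setminus\Sigma$ is connected. Thus $g=0$. It follows that
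$$\dim\mathcal A\le D\binom{a-1}{n}\le \frac{Da^n}{n!}.$$
This gives (1), because $a\le(n+1)(d+\kappa/n)$ and $(n+1)^n\le e^nn!$.

*Step 2: concentration.* Fix $i$, and write $y=y_i$ and $\Omega=\Omega_i$. We construct a nonzero $g\in\mathcal A$ with
$$\|g\|_{\mathcal A}^2\le 8(20/r^2)^{n+1}\int_\Omega|g|^2. \tag{2}$$

Among the holomorphic $n$-forms $f$ on $\Omega$ with $f(y)=\omega(y)$, choose one that minimizes $\int_\Omega|f|^2$, and call the minimum $\mu$. The form $\omega$ is square integrable on the bounded set $\Omega$, and evaluation at $y$ is continuous in $L^2$. So the minimum is attained and $0<\mu<\infty$.

Put
$$s=\|F-F(y)\|^2/r^2,\qquad t=\log s,\qquad \Phi=nt+\log(1+e^t).$$
Then $\Omega=\{s<1\}$ and $e^{-\Phi}=s^{-n}(1+s)^{-1}$. Up to an additive constant, $t=\frac1q\log\sum_j|F_j-F_j(y)|^{2q}$. So $t$ is smooth and plurisubharmonic on $Y\setminus\{y\}$. Since $\Phi$ is an increasing convex function of $t$,
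$$i\partial\bar\partial\Phi\ \ge\ \frac{s}{(1+s)^2}\,i\partial t\wedge\bar\partial t .$$

Choose a smooth $\theta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$, vanishes on $[\frac9{10},\infty)$, and has $|\theta'|\le3$. Let $\chi=\theta(s)$. Since $\partial\chi=s\theta'(s)\partial t$, the hypothesis of the $L^2$ estimate holds with $H=s(1+s)^2\theta'(s)^2$. Moreover,
$$He^{-\Phi}=s^{1-n}(1+s)\theta'(s)^2\le 9\cdot2^n\,\mathbf 1_\Omega .$$

Apply the estimate on the smooth affine variety $Y'=\{z\in Y:(Lz)_1\ne(Ly)_1\}$, where $\Phi$ is smooth. We obtain $u$ such that $g=\chi f-u$ is holomorphic on $Y'$ and
$$\int_{Y'}|u|^2s^{-n}(1+s)^{-1}\le9\cdot2^n\mu. \tag{3}$$
Since $(1+s)^{-n-1}\le\min(1,e^{-\Phi})$, the triangle inequality gives
$$\int_{Y'}|g|^2(1+s)^{-n-1}\le(1+3\cdot2^{n/2})^2\mu\le16\cdot2^n\mu. \tag{4}$$
In particular, $g$ extends holomorphically to $Y$.

Near $y$, the form $u=f-g$ is holomorphic, and $s=O(|\zeta|^2)$ in local coordinates $\zeta$ centred at $y$. The function $|\zeta|^{-2n}$ is not locally integrable, so (3) forces $u(y)=0$. Thus $g(y)=\omega(y)$, and the definition of $\mu$ gives
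$$\int_\Omega|g|^2\ge\mu. \tag{5}$$

Finally, $\|F-F(y)\|\le2R+1\le3R$, so $r^2(1+s)\le10R^2$. Hence
$$w\le(10/r^2)^{n+1}(1+s)^{-n-1}.$$
Together with (4) and (5), this proves (2).

*Step 3: counting.* Let $(g_l)$ be an orthonormal basis of $\mathcal A$, and put $\beta=\sum_l|g_l|^2$. By Cauchy–Schwarz, $|g|^2\le\|g\|_{\mathcal A}^2\,\beta$ for every $g\in\mathcal A$. Therefore (2) gives
$$\dim\mathcal A=\int_Y\beta w\ \ge\ \sum_{i=1}^M\int_{\Omega_i}\beta\ \ge\ \frac{M}{8(20/r^2)^{n+1}} .$$
Combining this with (1) proves the proposition. ∎

## 3. Proof of Theorem 1

### 3.1 Polynomial images

Call a finite set $S\subset\mathbb R^k$ *$m$-antipodal* if, for all distinct $x,y\in S$, there is a real polynomial $q$ of degree at most $m$ with
$$\|q\|_S\le1,\qquad q(x)=1,\qquad q(y)=-1 .$$
The following amplification by Chebyshev polynomials is a familiar device; compare [PV, §3].

**Lemma 6.** *Let $p:\mathbb R^k\to X$ have degree at most $d$. Let $S\subset\mathbb R^k$ be finite, with $p(S)\subset B_X$ and $\|p(x)-p(y)\|>\varepsilon$ for all distinct $x,y\in S$. Then $S$ is $m$-antipodal for some positive integer $m\le9d/\varepsilon$.*

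*Proof.* Let $j$ be the least odd integer with $j\ge2\pi/\varepsilon$. Then $j\le9/\varepsilon$, and $Q(t)=\sin(j\arcsin t)$ is a polynomial of degree $j$.

Given $x\ne y$, choose a functional $\varphi$ of norm at most $1$ such that $a=\varphi(p(x))$ and $b=\varphi(p(y))$ satisfy $a-b>\varepsilon$. Put
$$\lambda=\frac{2\sin(\pi/(2j))}{a-b}\le\frac12,\qquad q=Q\Big(\lambda\big(\varphi\circ p-\tfrac{a+b}2\big)\Big).$$
On $S$ the argument of $Q$ lies in $[-1,1]$. Also $q(x)=1$ and $q(y)=-1$. Take $m=jd$. ∎

Suppose in addition that $S\subset V$, with $V$ as in Section 2. Use the polynomials $q$, one for each pair of points, as the coordinates of $F$. Proposition 5 with $r=1$ gives
$$|S|\le160\,(20e)^n\,D\,\Big(\frac{9d}\varepsilon+\frac\kappa n\Big)^n. \tag{6}$$

*Proof of (a).* For $V=\mathbb C^n$, (6) reads $|S|\le160(180ed/\varepsilon)^n$. Apply this to $S^l$ and to the map
$$(x_1,\dots,x_l)\mapsto(p(x_1),\dots,p(x_l))$$
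into $X^l$ with the maximum norm. We get $|S|^l\le160(180ed/\varepsilon)^{nl}$. Take $l$-th roots, let $l\to\infty$, and note that $180e<500$.

*Proof of (b).* Take $M$ points of $p(\mathbb C^n)\cap B_X$ with pairwise distances greater than $\varepsilon$. Choose a norming functional for each difference, and compose these functionals with $p$ to form $F$. Proposition 5 with $r=\varepsilon/2$ gives
$$M\le8(80/\varepsilon^2)^{n+1}(ed)^n.$$
The same product argument improves this to $M\le(80ed/\varepsilon^2)^n$. ∎

### 3.2 Semialgebraic sets

We approximate by polar varieties, an idea also used in [BL].

**Lemma 7.** *Let $Z\subset\mathbb R^k$ be semialgebraic of dimension at most $n<k$ and complexity at most $\Delta$. Put $c=k-n$. The points of any finite set $S\subset Z$ can be moved, by arbitrarily small amounts, to real points of an algebraic set $V\subset\mathbb C^k$ that has pure dimension $n$, degree at most $(2\Delta)^c$, and interpolation degree $2c\Delta$.*

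*Proof.* Let $f_1,\dots,f_s$ be the polynomials defining $Z$. The Zariski closure of $Z$ has dimension at most $n$. So in generic real linear coordinates $(u,v)\in\mathbb R^n\times\mathbb R^c$, the set $Z$ has finite fibres over $u$.

For $x=(u,v)\in S$, take a closed ball $B_x$ about $x$ in $\{u\}\times\mathbb R^c$. Choose its radius small enough that $B_x\cap Z=\{x\}$, and that each $f_i$ with $f_i(x)\neq0$ has no zero in $B_x$. Let $I=\{i:f_i(x)=0\}$. A point of $B_x$ at which all $f_i$, $i\in I$, vanish has the same sign vector as $x$, so it lies in $Z$. Hence $I\ne\emptyset$, and there is no such point on the sphere $\partial B_x$.

Consider
$$Q=\prod_{i=1}^s(f_i^2+\tau),\qquad \deg Q\le2\Delta .$$
As $\tau\downarrow0$, we have $Q(x)=O(\tau^{|I|})$. By compactness, $Q\ge\gamma\tau^{|I|-1}$ on $\partial B_x$ for some $\gamma>0$ independent of $\tau$. Fix $\tau>0$ such that $Q(x)<\min_{\partial B_x}Q$ for all $x\in S$.

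For all small $\eta\in\mathbb R^c$, the function $Q-\langle\eta,v\rangle$ then attains its minimum over $B_x$ at a relative interior point $x'$. At that point the map
$$G=\nabla_vQ-\eta$$
vanishes. By Sard's theorem we may choose $\eta$ to be a regular value of each of the finitely many maps $v\mapsto\nabla_vQ(u,v)$ that occur. Then $dG$ has rank $c$ at each $x'$.

Let $V$ be the closure of $\{z\in\mathbb C^k:G(z)=0,\ \operatorname{rank}dG(z)=c\}$. It contains every $x'$ and is a union of $n$-dimensional irreducible components of $\{G=0\}$. By Bézout's inequality, $\deg V\le(2\Delta)^c$.

Choose $L$ and $\Sigma$ as in Section 2, so that $dG$ has rank $c$ everywhere on $Y$. Fix $\xi_0\notin\Sigma$, and restrict $G$ to the plane $L^{-1}(\xi_0)\cong\mathbb C^c$. Since $L$ is injective on the tangent spaces $\ker dG$ of $Y$, each point $a$ of the fibre is a nonsingular zero of this restriction. Write
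$$G(\zeta)=J_a(\zeta)(\zeta-a),$$
where $J_a$ is a $c\times c$ matrix of polynomials of degree at most $2\Delta$. Then $J_a(a)$ is the Jacobian matrix at $a$. Thus $\det J_a$ is nonzero at $a$, vanishes at every other zero of $G$ in the plane, and has degree at most $2c\Delta$. These determinants span the functions on the fibre. ∎

*Proof of (c).* If $n=k$ or $\Delta\ge d/\varepsilon$, the claim follows from (a) in $k$ variables. Otherwise, let $S\subset Z$ satisfy the hypotheses of Lemma 6. After multiplying $p$ by a constant slightly below $1$, these hypotheses survive small movements of $S$. By Lemma 7 and (6),
$$|S|\le C^n(2\Delta)^c\Big(\frac d\varepsilon+\frac{2c\Delta}n\Big)^n\le C^n(2\Delta)^c\Big(\frac d\varepsilon\Big)^ne^{2c}.\qquad∎$$

### 3.3 Sharpness

Let $X$ be the dual of the space of real polynomials of degree at most $d$, normed by the supremum on $[-1,1]$. Let $\gamma(t)\in X$ be evaluation at $t$. This is a polynomial map of degree $d$, and $\gamma([-1,1])\subset B_X$.

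Let $j$ be the largest odd integer with $j\le d$. Testing against $\sin(j\arcsin(\lambda(t-b)))$ for $|\lambda|\le\frac12$ gives
$$\|\gamma(a)-\gamma(b)\|\ge\min\Big(1,\frac{d|a-b|}{2\pi}\Big)\qquad(a,b\in[-1,1]).$$
For $\varepsilon<1$, a grid of step $7\varepsilon/d$ therefore gives at least $2d/(7\varepsilon)$ points with pairwise distances greater than $\varepsilon$. Products in the maximum norm give the lower bound $(2d/(7\varepsilon))^n$ in (a).

For (c), let $T$ consist of $\delta\le2d/(7\varepsilon)$ grid points. The set $Z=T^{k-n}\times\mathbb R^n$ has complexity at most $2\delta$ and gives at least $\delta^{k-n}(2d/(7\varepsilon))^n$ points. So (c) is sharp up to $C$ when $\Delta\le d/\varepsilon$. For larger $\Delta$ it is superseded by (a).

## 4. Proof of Theorem 2

Define a pseudometric on $E$ by
$$\rho(x,y)=\sup\{|Q(x)-Q(y)|:\ \deg Q\le md,\ \|Q\|_E\le1\}.$$
If a finite subset of $E$ has pairwise $\rho$-distances greater than $\varepsilon$, finitely many polynomials $Q$ witness this. They form a polynomial map of degree at most $md$ into some $\ell_\infty^N$, which sends $E$ into the unit ball. By Theorem 1, $E$ has an $\varepsilon$-net $A$ for $\rho$ with at most $(500md/\varepsilon)^n$ points in the real case, and at most $(500md/\varepsilon^2)^n$ points in the complex case.

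Let $\deg q\le d$ and $\|q\|_E\neq0$. Normalize so that $\|q\|_E=q(x)=1$ for some $x\in E$. Choose $a\in A$ with $\rho(x,a)\le\varepsilon$.

(a) Take $\varepsilon=1$, and write $q(a)=\cos\vartheta$ with $\vartheta\in[0,\pi]$. Compose $q$ with the Chebyshev polynomials of degrees $j=1,\dots,m$. The definition of $\rho$ gives $\cos j\vartheta\ge0$ for each such $j$. By induction on $j$, we get $j\vartheta\le\pi/2$. Thus $q(a)\ge\cos(\pi/(2m))$.

(b) Take $\varepsilon=\frac12$ and $Q=q^m$. Then $|q(a)|^m\ge\frac12$.

(c) Take $m=1$ and $\varepsilon=\frac12$. Apply Proposition 5, with $r=\frac14$ and $\kappa=D-1$, to each positive-dimensional irreducible component of the Zariski closure of $E$. The remaining components are finitely many points. This gives a net with $O_E(d^n)$ points, and we conclude as in (b). ∎

## 5. Proof of Theorem 3

We need an elementary lemma. Its proof compares reproducing kernels of different degrees, a comparison also used for meshes by Bos and Vianello [BV].

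**Lemma 8.** *Let $S$ be $m$-antipodal, with $|S|=M\ge2$. For some $\ell\le Cm\log^2M$, the restrictions to $S$ of polynomials of degree at most $\ell$ span a space of dimension at least $M/2$.*

*Proof.* Let $W_j\subset\ell_2(S)$ be the space of restrictions of real polynomials of degree at most $jm$. Let $k_x^j$ be the orthogonal projection onto $W_j$ of the indicator function of $x$. Then $\langle f,k_x^j\rangle=f(x)$ for $f\in W_j$.

The numbers $\|k_x^j\|^2$ are nondecreasing in $j$ and lie in $[1/M,1]$. So for each $x$, the inequality
$$\|k_x^{j+1}\|^2\le\tfrac54\|k_x^j\|^2$$
fails for at most $5\log M$ values of $j$. By averaging, there are an index $j\le10\log M$ and a set $S'$ of at least $M/2$ points at which it holds.

For $x\in S'$, write $k_x=k_x^j$ and $h_x=k_x^{j+1}-k_x^j$. By Pythagoras, $\|h_x\|\le\frac12\|k_x\|$. Given distinct $x,y\in S'$, choose $q$ as in the definition of antipodality. Since $qk_x,qk_y\in W_{j+1}$,
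$$\langle qk_y,k_x+h_x\rangle=\langle k_x,k_y\rangle,\qquad \langle qk_x,k_y+h_y\rangle=-\langle k_x,k_y\rangle .$$
Subtracting gives
$$2|\langle k_x,k_y\rangle|=|\langle qk_y,h_x\rangle-\langle qk_x,h_y\rangle|\le\|k_x\|\|k_y\| .$$

Let $l=\lceil\log_2M\rceil$. The matrix with entries $\big(k_x(y)/(\|k_x\|\|k_y\|)\big)^l$, for $x,y\in S'$, is strictly diagonally dominant. Hence the pointwise powers $(k_x)^l\in W_{jl}$, $x\in S'$, are linearly independent. ∎

*Proof of Theorem 3.* Let $S\subset V\cap\mathbb R^k$ satisfy the hypotheses of Lemma 6, with $M=|S|\ge2$. Inequality (6) with $\kappa=D-1$ gives
$$M\le D\,C^n(d/\varepsilon+D/n)^n. \tag{7}$$
This is the first of the two claimed bounds. It implies the second when $d/\varepsilon\ge D$.

If $d/\varepsilon<D$, then (7) gives $\log M\le Cn\log2D$. So Lemma 8 holds with $\ell\le C(d/\varepsilon)n^2\log^2(2D)$. By Chardin's bound on Hilbert functions [Cha], polynomials of degree at most $\ell$ restrict to a space of dimension at most $D\binom{\ell+n}n$ on $V$. Therefore
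$$M\le2D\,e^n(1+\ell/n)^n\le D\big(Cn\log^2(2D)\,d/\varepsilon\big)^n.\qquad∎$$

**Remark 9.** The term $\kappa$ cannot be dropped from Proposition 5. Let $m\ge2$ and $k=2^m$. Consider the curve in $\mathbb C^{2k+1}$ given by
$$z_jw_j=\tfrac1{16},\qquad z_j^m+w_j^m=t-j/k\qquad(1\le j\le k).$$
It has degree $D\le(2m)^k$. Over each $t=i/k$, $1\le i\le k$, it has $(2m)^k$ points, all in the closed unit polydisc.

At these points $z_i^m=\pm\sqrt{-1}\,4^{-m}$, so $|z_i|=|w_i|=\frac14$. For $j\ne i$, one of $|z_j|,|w_j|$ is at least $2^{-3/2}$ and the other is at most $2^{-5/2}$. Hence all $k(2m)^k\ge2^mD$ points have pairwise $\ell_\infty$ distances at least $1/(Cm)$. So no bound of the form $D(C/r)^C$ holds for complex curves.

## 6. Proof of Theorem 4

Let $x_1,\dots,x_M\in V\cap B$ have pairwise distances greater than $\varepsilon$. Put $\delta=\varepsilon/(2\pi)$.

*Choosing hyperplanes.* Let $h(z)=\langle g,(z,1)\rangle$, where $g$ is a standard Gaussian vector in $\mathbb R^{N+1}$. For $x,y\in B$, the probability that $h(x)h(y)<0$ is $\alpha/\pi$, where $\alpha$ is the angle between $(x,1)$ and $(y,1)$. These vectors have length at most $\sqrt2$ and span a parallelogram of area at least $|x-y|$. So $\alpha\ge\sin\alpha\ge|x-y|/2$.

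Take $T\ge4n/\delta$ independent copies $h_1,\dots,h_T$, and set
$$V_I=\{z\in V:h_j(z)=0\text{ for all }j\in I\}.$$
For large $T$ there is a realization with the following two properties.

1. For $a\ne b$, at least $\delta T$ indices $j$ satisfy $h_j(x_a)h_j(x_b)<0$.
2. $V_I$ has at most $K$ path components if $|I|\le n$, and is empty if $|I|>n$.

The first holds with probability tending to $1$, by the law of large numbers. The second holds almost surely. Indeed, the intersection of $j\le N$ of the hyperplanes has an absolutely continuous law on the affine Grassmannian, and more than $N$ of them almost surely have no common point. Fix such a realization.

By property 1, the sets
$$U_a=\big\{z\in V:\ \#\{j:h_j(z)h_j(x_a)\le0\}<\delta T/2\big\}$$
are pairwise disjoint. Form a random set $R\subset\{1,\dots,T\}$ by including each index independently with probability $\lambda=4n/(\delta T)$.

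*Claim. For each $a$, with probability at least $\frac12$ there is a set $I\subset R$ with $|I|\le n$ such that $U_a$ contains a whole path component of $V_I$.*

To prove the claim, we move a point $z\in V_I$ and examine indices one at a time, to learn whether they lie in $R$. Start with $z=x_a$, with $I=\emptyset$, and with no index examined. Repeat the following round.

- If the path component of $z$ in $V_I$ lies in $U_a$, stop with success.
- Otherwise choose, by a fixed rule, a path in $V_I$ from $z$ to a point outside $U_a$, and move $z$ along it. Whenever $h_j(z)=0$ for an unexamined index $j$, including at the start of the path, examine $j$. If $j\in R$, add $j$ to $I$ and begin a new round from the current point.
- If the end of the path is reached and no new round begins, stop with failure.

Since $z\in V_I$ throughout, property 2 gives $|I|\le n$. So the procedure terminates. Let $J$ be the final set of examined indices; then $I=J\cap R$. Whether $j$ is examined is independent of whether $j\in R$. Therefore
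$$\lambda\,\mathbb E|J|=\mathbb E|I|\le n,\qquad\text{so}\qquad \mathbb E|J|\le\delta T/4 .$$

On failure, the final point lies outside $U_a$. By continuity, at least $\delta T/2$ of the $h_j$ have vanished along the way, and all these indices were examined. By Markov's inequality, failure has probability at most $\frac12$. This proves the claim.

The components found for different $a$ are distinct, because the $U_a$ are disjoint. Taking expectations,
$$\frac M2\le K\sum_{j=0}^n\binom Tj\lambda^j\le K\sum_{j=0}^n\frac{(4n/\delta)^j}{j!}\le K\Big(\frac{4e}\delta\Big)^n=K\Big(\frac{8\pi e}{\varepsilon}\Big)^n .$$
Since $8\pi e<69$, the theorem follows. ∎

## 7. Further consequences

**Tensors.** Tensors in $\mathbb R^{n_1\times\dots\times n_d}$ of CP rank at most $r$ form the image of a degree $d$ map in $r\sum n_i$ variables. By Theorem 1(a), in every norm, including the Frobenius, spectral, nuclear and maximum norms,
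$$\log\mathcal N\big(\{\operatorname{rank}\le r\}\cap B_X,\varepsilon\big)\le r\Big(\sum_in_i\Big)\log\frac{500d}\varepsilon .$$
The Frobenius bounds in [ZK1] have an extra term of order $r(\sum n_i)\sum\log n_i$, or of order $d^2r^2\log r$ when $r\le\min n_i$. Likewise, any tensor network with $d$ cores and $W$ entries in total has entropy at most $W\log(500d/\varepsilon)$ in the unit ball.

**Sketching.** Let $p:\mathbb R^n\to\mathbb R^N$ have degree at most $d$. The unit vectors $p(x)/|p(x)|$ lie in the image of $(t,x)\mapsto tp(x)$. By Theorem 1(a) and Dudley's inequality, they form a set of Gaussian width $O(\sqrt{n\log2d})$. By the matrix deviation inequality [Ve], a normalized Gaussian matrix with
$$O\big(\varepsilon^{-2}(n\log 2d+\log(1/\delta))\big)$$
rows preserves the lengths of all vectors in $p(\mathbb R^n)$ up to a factor $1\pm\varepsilon$, with probability at least $1-\delta$. The bound in [ZK2] has $n\log(nd)$ in place of $n\log2d$.

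**Uniform entropy without weight bounds.** Let $f_\theta$, $\theta\in\mathbb R^W$, be real functions on an arbitrary set. Suppose that $\theta\mapsto f_\theta(x)$ is a polynomial of degree at most $d$ for each $x$. Then, in the supremum norm,
$$\mathcal N\big(\{f_\theta:\sup|f_\theta|\le1\},\varepsilon\big)\le(500d/\varepsilon)^W .$$
Indeed, the separation of finitely many functions is witnessed by finitely many inputs, so Theorem 1(a) applies. For a network of depth $L$ with fixed polynomial activations of degree at most $s$, one can take $d=(s+1)^L$. No bound on the weights or inputs is needed, and the sample size does not appear.

**A Carl inequality for polynomial models.** Suppose that $K\subset B_X$ and $\alpha>0$. Suppose also that, for every $n$, each point of $K$ is at distance less than $n^{-\alpha}$ from $p_n(\mathbb R^n)$, where $\deg p_n\le d$. Then
$$\log\mathcal N(K,\varepsilon)\le C_\alpha\log(2d)\,\varepsilon^{-1/\alpha}.$$
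For linear subspaces this is Carl's inequality [Ca].

To prove it, put $\varepsilon_j=2^{-j\alpha}$. Consider points of $K$ in a ball of radius $4\varepsilon_{j-1}$, with pairwise distances greater than $4\varepsilon_j$. Move each by less than $\varepsilon_j$ into the image of $p_{2^j}$. The new points lie in a ball of radius $5\varepsilon_{j-1}$ and are more than $2\varepsilon_j$ apart. By Theorem 1(a), there are at most $(C_\alpha d)^{2^j}$ of them. Hence
$$\mathcal N(K,4\varepsilon_j)\le(C_\alpha d)^{2^j}\,\mathcal N(K,4\varepsilon_{j-1}).$$
Iterating from $\mathcal N(K,4)=1$ gives the claim.
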